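\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{exam}[theo]{Example}
\newenvironment{pf}{\medskip\noindent{\bf Proof:}}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\res}{\mathrm{res}}

\begin{document}
\title{Equipartitions of Masses by Hyperplanes\\ and the Characteristic of a Finite Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $J(d,k)$ be the largest number of masses in $\R^d$ which always admit an equipartition by $k$ hyperplanes. For every fixed $k$ we determine $J(d,k)$ up to an error which is bounded on average. Let $P$ be the product of the $2^k-1$ nonempty subsums of $x_1+\dots+x_k$, and let $2^{\chi(m)}$ be the characteristic of the ring $\Z[x_1,\dots,x_k]/(x_1^m,\dots,x_k^m,P-2)$. We prove that $J(d,k)\ge 2\chi(\lceil d/2\rceil)-2$ for every $d$, and that the difference between the two sides is at most a constant multiple of an explicit $2$-adic function of $d$. In particular, the proportion of dimensions in which the difference exceeds $\lambda$ decays exponentially in $\lambda$. The equipartitions come from a linearization of Drinfeld level structures. The masses without equipartitions come from the vanishing of the complete obstruction in equivariant stable homotopy.
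\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Problem and the Main Theorem}

\begin{defin}
A {\em mass} is a finite Borel measure on $\R^d$ with a density. A collection of $k$ hyperplanes is an {\em equipartition} of a mass if its $2^k$ orthants have equal measure. The triple $(d,j,k)$ is {\em admissible} if any $j$ masses in $\R^d$ have a common equipartition by $k$ hyperplanes. We write $J(d,k)$ for the largest such $j$ and $\Delta(j,k)$ for the least such $d$.
\end{defin}

The Gr\"unbaum--Hadwiger--Ramos problem asks which triples are admissible. Our answer involves two arithmetic functions. Fix $k\ge2$, write $\nu_2$ for the $2$-adic valuation, and put
\[
n=2^k-1,\qquad P=\prod_{\emptyset\ne S\subseteq\{1,\dots,k\}}\ \sum_{i\in S}x_i\ \in\Z[x_1,\dots,x_k].
\]

\begin{defin}
For $m\ge1$ let $2^{\chi(m)}$ be the characteristic of the finite ring
\[
\Z[x_1,\dots,x_k]/(x_1^m,\dots,x_k^m,\,P-2),
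\]
and let
\[
\rho(m)=1+\max\{\nu_2(am+b)-2\log_2(|b|+1)\},
\]
where $a,b$ range over the integers with $1\le a\le kn$ and $am+b\neq0$.
\end{defin}

\begin{theo}\label{main}
For every $k\ge2$ there is a constant $C_k$ such that, for all $d\ge 1$ and $m=\lceil d/2\rceil$,
\[
2\chi(m)-2\ \le\ J(d,k)\ \le\ 2\chi(m)+C_k\,\rho(m).
\]
\end{theo}

\begin{cor}\label{mean}
The number of $d\le N$ with $|J(d,k)-2\chi(\lceil d/2\rceil)|>\lambda$ is $O(2^{-\lambda/C_k}N)$. In particular the mean of this error over $d\le N$ is bounded independently of $N$.
\end{cor}

The function $\chi$ can be read off the coefficients of the powers of $P$. Let $v(m,c)\le\infty$ be the least $2$-adic valuation of a coefficient of $P^c$ at a monomial whose exponents are all less than $m$. Modulo $(x_1^m,\dots,x_k^m)$, the element $P^c$ is a multiple of $2-P$ exactly when the finite sum $\sum_{s\ge0}P^{c+s}/2^{s+1}$ is integral. The terms have different degrees, so
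\begin{equation}\label{chi}
\chi(m)-1=\max_{c\ge0}\,\bigl(c-v(m,c)\bigr).
\end{equation}
Thus $(2m-1,2c,k)$ is admissible as soon as, for some $s\ge0$, one of these coefficients of $P^{c+s}$ is not divisible by $2^{s+1}$. The second inequality of Theorem~\ref{main} says that this condition is nearly necessary.

One would like to replace $\rho(m)$ by $1$, so that the error is bounded in every single dimension. This is not proved here. The constant $C_k$ depends on the nilpotence theorem and is not explicit.

\subsection{History of the Problem}

The question goes back to Gr\"unbaum \cite{Gr} and Hadwiger \cite{Ha}. Avis \cite{Av} and Ramos \cite{Ra} showed that an admissible triple satisfies
\begin{equation}\label{ramos}
kd\ge nj,
\end{equation}
and Ramos conjectured the converse. Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite{MVZ} used the reduction of $P$ modulo $2$ to prove that $\Delta(2^q+r,k)\le2^{q+k-1}+r$ for $0\le r<2^q$. To our knowledge this is still the best general bound in print. Its distance from (\ref{ramos}) is in general linear in $j$.

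The main theorem of the 2003 version of \cite{MVZ} states that $(6l+2,4l+1,2)$ is admissible if a signed count of cyclic words is not divisible by $4$. Blagojevi\'c, Frick, Haase and Ziegler \cite{BFHZ1,BFHZ2} pointed out gaps in its proof. They established the conjecture for $k=2$ when $j$ is within one of a power of two, and the values $\Delta(2,3)=5$ and $\Delta(4,3)=10$. In 2026 the conjecture was disproved by Sober\'on \cite{So}, who showed that $\Delta(1,4)=5$, and for two hyperplanes by Frick \cite{Fr}, who showed that $\Delta(4l-2,2)\ge6l-2$ for $l\ge2$. Both results exceed the bound (\ref{ramos}) by one dimension.

Theorem~\ref{main} replaces the test modulo $4$ by a test modulo all powers of two, valid for all $k$, and adds a converse. For $k=2$ the first inequality is essentially the Brown--Peterson computation of Astey \cite{As} and Davis \cite{Da} for immersions of projective spaces. Other borrowed ideas are credited where they are used.

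\subsection{Notation}

Constants may depend on $k$. In Sections~\ref{technique} and \ref{results}, $m$ is a sufficiently large integer, and
\[
c_0=\lfloor k(m-1)/n\rfloor,\qquad \delta(c)=k(m-1)-nc,\qquad \bar v(R)=v(m,c_0-R).
\]
The function $\bar v$ is nonincreasing on $0\le R\le c_0$. By (\ref{chi}),
\[
\chi(m)=c_0+1-w,\qquad\mbox{where}\quad w=\min_R\,(R+\bar v(R)).
\]

Let $K=\{\pm1\}^k\subset T=U(1)^k$ and $G=K\rtimes S_k$. Let $L_i$ be the coordinate characters of $T$, and put $L_S=\bigotimes_{i\in S}L_i$, $W=\bigoplus_iL_i$ and $U=\bigoplus_{S\ne\emptyset}L_S$. Permuting the summands makes $W$ and $U$ representations of $G$ as well. Then $U$ is the complexification of the real test representation $U_k$ of \cite{MVZ}. We write $a_V:S^0\to S^V$ for the Euler class of a representation, and $e=a_U$. Spectra are localized at $2$ unless we say otherwise.

\section{Proof Technique}\label{technique}

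\subsection{Outline of the Argument}

The first inequality of Theorem~\ref{main} is proved in Section~\ref{cohom}, which can be read independently. The second is proved in the following steps.

\begin{enumerate}
\item A nowhere zero equivariant map on a Stiefel manifold can be converted into masses with no equipartition. Such a map exists if a stable homotopy class $o_G(c)$ vanishes.
\item The valuation $\bar v(R)$ decreases only logarithmically in $R$.
\item Consequently $o_G(c)$ is divisible by a large power of two, and is a transfer from $K$.
\item Over $K$, a factor $2$ can be exchanged for a factor $e$. This lowers the dimension of the class.
\item Complex bordism detects the class up to a small power of two. This keeps it divisible until its dimension is exhausted.
\end{enumerate}

\subsection{From Equivariant Maps to Masses}

Let $\St$ be the free $G$-manifold of orthonormal $k$-frames in $\R^d$. A real Schwartz function $\phi$ defines a smooth equivariant map $\mathcal T\phi:\St\to U_k$ by
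\[
(\mathcal T\phi)_S(u)=\int\phi(x)\prod_{i\in S}\mathrm{sgn}\langle u_i,x\rangle\,dx .
\]
The use of Gaussians and their perturbations to reduce the problem to frames is taken from \cite{So,Fr}. Call a compact invariant set $Z\subset\St$ {\em sparse} if frames from different orbits of $Z$ span subspaces which meet only in $0$.

\begin{lema}\label{approx}
On a sparse set $Z$, every continuous equivariant map $f:Z\to U_k$ is a uniform limit of maps $\mathcal T\phi$.
\end{lema}

\begin{pf}
We treat $q=1,\dots,k$ in turn. It suffices to approximate the components with $|S|=q$ by a map $\mathcal T\phi$ whose components with $|S|<q$ vanish on $Z$. Take an odd smooth function $\beta$ supported in $1\le|t|\le2$ with $\int\beta(t)\,dt/t=1$. For $u\in Z$ and $|S|=q$ put
\[
F\Bigl(\sum_{i\in S}t_iu_i\Bigr)=(\pi\sqrt{-1})^q f_S(u)\prod_{i\in S}\beta(t_i).
\]
By sparseness and equivariance this is a well defined continuous function on a closed subset of $\R^d$, and $F(-\xi)=\overline{F(\xi)}$. Its support is compact and misses the closed union of the spans of fewer than $q$ vectors of a frame in $Z$. Extend $F$ to $\R^d$ and approximate it uniformly by a smooth function, preserving the symmetry and these support properties. The result is the Fourier transform of a real Schwartz function $\phi$. On $Z$, Fourier inversion gives $(\mathcal T\phi)_S=0$ for $|S|<q$, and for $|S|=q$ it gives
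\[
(\mathcal T\phi)_S(u)=(\pi\sqrt{-1})^{-q}\int\widehat\phi\Bigl(\sum_{i\in S} t_iu_i\Bigr)\prod_{i\in S}\frac{dt_i}{t_i},
\]
which is uniformly close to $f_S(u)$.
\end{pf}

\begin{prop}\label{realize}
Let $j$ be large and $d=nj/k+o(j)$. If there is a nowhere zero equivariant map $\St\to U_k^{\oplus j}$, then $(d,j+1,k)$ is not admissible.
\end{prop}

\begin{pf}
We first show that, after adding arbitrarily small maps $\mathcal T\phi_i$ to any $j-1$ smooth equivariant maps $\St\to U_k$, we may assume that their common zero set is sparse. Consider the pairs of frames $u,u'$ whose spans meet nontrivially and which share exactly $q<k$ lines. They form a semialgebraic set of dimension at most $(2k-q)d$ if $q\ge1$, and at most $(2k-1)d+2k$ if $q=0$.

For such a pair, take the functionals $(\mathcal T\phi)_S(u)$ for all $S$, and $(\mathcal T\phi)_S(u')$ for those $S$ which involve an unshared line. These $2n-2^q+1$ functionals of $\phi$ are linearly independent, since a function of the signs of the $\langle u_i,x\rangle$ does not jump across $(u'_l)^\perp$ when $u'_l$ is unshared. We have $(2^q-1)/q<n/k$ for $0<q<k$, so in every case $(j-1)(2n-2^q+1)$ exceeds the dimension above. Apply Sard's theorem on each of countably many compact pieces of strata, and then Baire's theorem. It follows that for generic $(\phi_i)$ no such pair consists of two zeros.

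Now let $(f_1,\dots,f_j)$ be smooth, equivariant and nowhere zero. For $i=1,\dots,j$ in turn, perturb the components other than $f_i$ as above. Then use Lemma~\ref{approx} to replace $f_i$ by a map $\mathcal T\phi_i$ which is close to $f_i$ on their zero set. No common zero is created. We end with a nowhere zero map $(\mathcal T\phi_1,\dots,\mathcal T\phi_j)$.

Take the standard Gaussian, together with the densities $(1+|x|^2)^{-d}+\varepsilon\phi_i$, which are positive for small $\varepsilon$. An equipartition of the Gaussian consists of mutually orthogonal hyperplanes through the origin. Their frame of normals $u$ gives an equipartition of the $i$-th density only if $\mathcal T\phi_i(u)=0$.
\end{pf}

A closed free $\Gamma$-manifold $Z$ with a stable isomorphism $TZ\cong V$ has a class $[Z]\in\pi_V^\Gamma(E\Gamma_+)$. Multiplication by an Euler class replaces $Z$ by the zero set of a generic section. For $\Gamma=G,K,T$ put
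\[
X_\Gamma(c)=\bigl(E\Gamma_+\wedge S^{\,cU-mW+\R^k}\bigr)^\Gamma,
\]
where $G$ acts on $\R^k$ through $S_k$. The spectra $X_G(c)$ and $X_K(c)$ are Thom spectra with bottom cell in dimension $-2\delta(c)-k$. The spectrum $X_T(c)$ has only even cells, beginning in dimension $-2\delta(c)$.

Take $d=2m$. The inner products $\langle u_i,u_l\rangle$, $i<l$, cut $\St$ out of $(S^{2m-1})^k$. They take values in a real summand $\Theta$ of $U$. Define classes in $\pi_0X_\Gamma(c)$ by
\[
o_G(c)=a_{cU-\Theta}[\St],\qquad o_\Gamma(c)=e^c[(S^{2m-1})^k]\quad(\Gamma=K,T).
\]
Both $o_G(c)$ and $o_T(c)$ restrict to $o_K(c)$, and $e\,o_\Gamma(c)=o_\Gamma(c+1)$.

\begin{cor}\label{obstruction}
If $0\le\delta(c)=O(\log m)$ and $o_G(c)=0$, then $(2m,2c+1,k)$ is not admissible.
\end{cor}

\begin{pf}
The class also vanishes at each odd prime, because a Sylow subgroup fixes a nonzero vector of $cU-\Theta$. So it vanishes integrally. Since $\St$ is $(2m-k-1)$-connected, the class already vanishes in the twisted stable homotopy of $\St/G$. There it is Poincar\'e dual to the stable cohomotopy Euler class of the bundle associated with $cU-\Theta$. This Euler class is the only obstruction to a nowhere zero section when the dimension of the base is less than $2(\mathrm{rank}-1)$, see \cite[Part II, \S4]{CJ}. Now apply Proposition~\ref{realize}.
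\end{pf}

\subsection{Divisibility of the Coefficients}

\begin{prop}\label{regular}
There is a constant $C$ such that
\[
\bar v(R)\ \ge\ w-C\rho(m)-C\log_2(R+2)\qquad(0\le R\le c_0).
\]
In particular $w=O(\log m)$, that is, $\chi(m)=km/n-O(\log m)$.
\end{prop}

The second statement is the case $R=c_0$ of the first, since $\bar v(c_0)=0$ and $\rho(m)=O(\log m)$. The first needs two lemmas.

\subsubsection{Reduction of poles}

Reduction of poles with a logarithmic loss of precision is familiar for normal crossing divisors with good reduction \cite{AKR}. Our arrangement has bad reduction for $k\ge3$, so we use different lifts near different points.

Let $F$ be the space of linear forms over $\F_2$ in $r$ variables. For each nonzero $S\in F$ choose an integral linear form $\ell_S$ lifting it. Fix $A\ge1$ and $R\ge0$. For an integer vector $t=(t_S)$ consider the de Rham complexes
\[
\mathcal C^i(t)=\prod_S\ell_S^{\,t_S-i}\cdot\Omega^i_{(\Z/2^A)[x]},\qquad \mathcal Q(t)=\mathcal C(t)/\mathcal C(t+R).
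\]
Here $t+R$ is obtained by adding $R$ to every entry. The complexes are graded by weight, with $x_i$ and $dx_i$ of weight one. For a subspace $F'$ put $t(F')=\sum_{0\ne S\in F'}t_S$.

\begin{lema}\label{poles}
There is an integer $b$, depending only on $r$, with the following property. Suppose that for every subspace $0\ne F'\ne F$ no multiple of $2^p$ lies within $b(R+A)$ of $t(F')$. Then $2^{bp}$ times the natural map $\mathcal Q(t+bA)\to\mathcal Q(t)$ is zero on cohomology in all weights greater than $(t+R)(F)$. If the hypothesis also holds for $F'=F$, this map is zero on cohomology in all weights.
\end{lema}

\begin{pf}
We use induction on $r$. By Cartan's formula for the Euler field, the map $\mathcal Q(t+1)\to\mathcal Q(t)$ multiplied by the weight is null homotopic. The weights up to $(t+R)(F)$ which occur in $\mathcal Q(t)$ are within $O(R+1)$ of $t(F)$. So the second assertion follows from the first.

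Each $\mathcal Q^i(t)$ is free over $(\Z/2^A)[x]/(\prod\ell_S^R)$ on generators of weight at most $t(F)$. Its local cohomology at the origin therefore vanishes in weights above $(t+R)(F)$. In those weights the cohomology of $\mathcal Q(t)$ equals its hypercohomology on punctured affine space. The complexes have $r+1$ terms, so a composite of $r+1$ maps which are zero on cohomology sheaves is zero on hypercohomology. It thus suffices to prove the assertion on the stalk at each point other than the origin.

Let $F'\neq F$ consist of the forms vanishing at that point. Choose coordinates $(x',x'')$ with $x'$ lifting a basis of $F'$, and new lifts $\ell'_S$ which involve only $x'$ when $S\in F'$. By the binomial theorem, $(\ell'_S)^s\in\ell_S^{s-A}(\Z/2^A)[x]$ for every integer $s$, and symmetrically. Hence $\mathcal Q(t+2A)\to\mathcal Q(t)$ factors through the complex $\mathcal Q'(t+A)$ formed with the new lifts.

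The forms outside $F'$ are units at our point. So the stalk of $\mathcal Q'(t)$ is a localization of the complex defined using only $S\in F'$. This localization commutes with cohomology, because the differential is linear over $2^A$-th powers. Filter the latter complex by the number $q$ of differentials $dx''$. The quotients are direct sums of copies of the complex $\mathcal Q(t-q)$ belonging to $F'$. Applying the inductive hypothesis $r+1$ times proves the assertion on the stalk. In total we have shifted $t$ by $O(A)$ and multiplied by $2^{O(p)}$.
\end{pf}

\subsubsection{Nonvanishing at the largest scale}

\begin{lema}\label{top}
For every $\gamma>0$, the numbers $\bar v(\lfloor\gamma m\rfloor)$, where defined, are bounded as $m\to\infty$.
\end{lema}

\begin{pf}
Put $c=c_0-k$. We first show that $v(m,c)=o(m)$. Suppose that $v(m,c)\ge A$. On $\mathbb P^{k-1}$ over $\Z_2$, with coordinate divisor $B_0$, consider the complex of rational forms
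\[
\mathcal K^i=(x_1\cdots x_k)^mP^{-c-i}\cdot\mathcal O\bigl(n(c+i)-km\bigr)\otimes\Omega^i(\log B_0).
\]
Each term is a sum of negative line bundles, so it has cohomology only in degree $k-1$, also modulo $2^A$.

In the \v Cech--de Rham complex of the standard cover, the constant $1$ on the torus is a cocycle $\zeta$ of degree $k-1$. Its class in $H^{k-1}(\mathcal K^0)$ is $P^c/(x_1\cdots x_k)^m$, which is zero modulo $2^A$. Solving successively in $\mathcal K^0,\mathcal K^1,\dots$ gives
\begin{equation}\label{cobound}
\zeta=\mbox{coboundary}+2^A\zeta'.
\end{equation}
The \v Cech complex of a line bundle splits by monomials. So $\zeta'$ can be taken to be an integral combination of terms $x^\alpha P^{-l}$ times constant logarithmic forms, with $|\alpha|,l=O(m)$.

Let $\Pi\to\mathbb P^{k-1}$ be the permutohedral toric variety, obtained by blowing up the coordinate subspaces, and let $B$ be its toric boundary. Remove the strict transforms of the hyperplanes $\sum_{i\in S}x_i=0$ with $|S|\ge2$. Their sum is ample and misses the torus fixed points. Hence the complement $\Pi^\circ$ is smooth and affine, and its special fibre meets every stratum of $B$. Along the component of $B$ over $\{x_i=0:i\in I\}$, sections of $\mathcal K^i$ have order at least $|I|m-(2^{|I|}-1)(c+i)>0$. So (\ref{cobound}) pulls back to the \v Cech complex of $\Omega^\bullet(\log B)(-B)$ on a fixed affine cover of $\Pi^\circ$.

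Pass to overconvergent sections and invert $2$. The complex $\Omega^\bullet(\log B)(-B)$ is resolved by the de Rham complexes of the closed strata. We use two facts about the rigid cohomology of a smooth variety over $\F_2$: it is finite dimensional \cite{Be}, and $H^q$ has Frobenius weights at least $q$ \cite{Ch}. Therefore our complex has finite dimensional cohomology, and its weight zero part is computed by the groups $H^0$ of the strata. These groups are the same for $\Pi$ and $\Pi^\circ$. On $\Pi$, the class of $\zeta$ is nonzero, since it generates $H^{k-1}(\mathcal O(-B))$. It lies in $H^{k-1}(\Pi,B)=H_c^{k-1}(\mathbb G_m^{k-1})$, which has weight zero. So $\zeta$ is not a coboundary on $\Pi^\circ$.

The coboundaries have finite codimension in the cocycles, so they are closed by the open mapping theorem \cite[\S8]{Sc}. Hence there is a continuous functional $\mathcal I$, independent of $m$, which kills them and has $\mathcal I(\zeta)=1$. The components of $\zeta'$ are integral polynomials of degree $O(m)$ in fixed generators. Continuity gives $|\mathcal I(\zeta')|_2\le C_\lambda\lambda^m$ for every $\lambda>1$. Applying $\mathcal I$ to (\ref{cobound}) yields $A=o(m)$.

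Now fix a small $\varepsilon>0$ and a large $M$. Write $2^tm_1\le m<2^t(m_1+1)$ with $M\le m_1<2M$. By the above there is $c_1=km_1/n-O(1)$ with $u=v(m_1,c_1)\le\varepsilon m_1$. Since $P(x^{2^t})\equiv P^{2^t}$ modulo $2$, the polynomial $P(x^{2^t})^{c_1}$ is a multiple of $P^{2^t(c_1-u)}$ modulo $2^{u+1}$. Therefore $v(m,2^t(c_1-u))\le u\le2\varepsilon M$. Finally $2^t(c_1-u)\ge c_0-\lfloor\gamma m\rfloor$ for suitable $\varepsilon$ and $M$.
\end{pf}

\noindent{\bf Proof of Proposition~\ref{regular}:}
Take $r=k$ and $b\ge k$ in Lemma~\ref{poles}, with the factors of $P$ as lifts. Put
\[
p(R)=\lceil2\rho(m)+3\log_2(R+2)\rceil+C_0,\qquad A=2b\,p(R),
\]
where $C_0$ is a large constant. Let $R\le\gamma m$, with $\gamma$ small. Choose $t$ so that $\mathcal C^k(t)=P^{c_0-R-bA}(x_1\cdots x_k)^{-m}\Omega^k$, and apply the lemma with $R'=R+bA-k$ in place of $R$. Note that $(t+R')(F)<0$.

Let $F'$ have dimension $0<q<k$ and contain $q'$ of the coordinates. Then
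\[
n\,t(F')=am+O(R+A),\qquad a=(2^q-1)k-q'n.
\]
Here $a\ne0$, since otherwise $k$ would be divisible by $n/(2^{\gcd(q,k)}-1)\ge2^{k/2}+1>k$. For small $\gamma$ the integers $am+O(R+A)$ are thus nonzero. By the definition of $\rho$ they are not divisible by $2^{p(R)}$. So the lemma applies in weight zero.

The coefficient of $dx_1\cdots dx_k/(x_1\cdots x_k)$ is a functional on the integral top forms of weight zero, and it kills exact forms. On the integral versions of $\mathcal C^k(t+bA)$, $\mathcal C^k(t+R')$ and $\mathcal C^k(t)$, its least valuations are $\bar v(R)$, $\bar v(k)$ and $\bar v(R+bA)$. Hence
\begin{equation}\label{alternative}
\bar v(R)+b\,p(R)\ \ge\ \min\{\bar v(k),\ \bar v(R+bA)+A\}.
\end{equation}
By Lemma~\ref{top}, some $R\le\gamma m$ minimizes $\bar v+bp$ on $[0,c_0]$ up to an additive constant which does not depend on $C_0$. For this $R$ we have $\bar v(R+bA)\ge\bar v(R)-O(\log p(R))$. If $C_0$ is large, the second entry of the minimum in (\ref{alternative}) therefore exceeds the left side. It follows that $w\le k+\bar v(k)\le\min(\bar v+bp)+O(1)$. \hfill$\square$

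\subsection{Homotopy and Bordism Computations}

\subsubsection{Dividing powers of two by the Euler class}

For a group of order two the next result goes back to Landweber \cite{La}. The proof uses Smith's idempotents \cite[\S4]{HS}, applied to equivariant projective spaces as by Kuhn and Lloyd \cite{KL}, and the genericity argument of \cite{HPS}.

\begin{prop}\label{mu}
There are an integer $b_0\ge1$ and classes $\mu_s\in\pi^K_{sU}(\Sp)$, $s\ge0$, each divisible by $e$, such that $e\mu_{s+1}=2\mu_s$ and $\mu_0$ has degree $2^{b_0}$ on $K$-fixed points.
\end{prop}

Transfers from proper subgroups annihilate $e$. So $\mu_0$ acts as $2^{b_0}$ on every multiple of $e$.

\begin{pf}
{\em Step 1.} Let $X=\mathbb P(\R[K]^2)_+\vee\mathbb CP^{2^k}$, with trivial action on the second summand. If $H\subseteq K$ has index $2^q$, then $X^H$ is the wedge of $\mathbb CP^{2^k}$ and $2^{k-q}$ copies of $\R P^{2^{q+1}-1}_+$. Its reduced mod $2$ cohomology $V_H$ has dimension $D=3\cdot2^k$ for every $H$.

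The partition $(D,D-1,\dots,1)$ of $N=D(D+1)/2$ has odd hook lengths. Its normalized Young symmetrizer $\mathbf y$ is thus a $2$-local idempotent. It kills $V^{\otimes N}$ when $\dim V<D$. Let $Y_0=\mathbf yX^{\wedge N}$, so that the geometric fixed points are $\Phi^HY_0=\mathbf y(X^H)^{\wedge N}$. A Schur functor is nonzero on a rational superspace of dimension $(i|i')$ if row $i+1$ of its diagram has length at most $i'$, see \cite{BR}. For $X^K$ we have $(i|i')=(D-2^k|2^k)$. So $\Phi^KY_0$ is rationally nontrivial.

Let $q\ge1$. Every Milnor element $P^s_t$ with $s<t$ and degree less than $2^{q+1}-1$ acts nontrivially on $V_H$, say $P_t^sz\ne0$. Consider the exterior Hopf algebra on $P_t^0,\dots,P_t^s$, whose monomials have distinct degrees. Over it, $V_H$ has a filtration with one quotient spanned by $z,P^s_tz$ and all other quotients of dimension one. On the tensor powers of the associated graded module, $P_t^s$ acts as a derivation. On that module itself, its homology has dimension $D-2$. By the K\"unneth formula, $H^*(\Phi^HY_0)$ is $P^s_t$-acyclic.

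\smallskip
{\em Step 2.} Let $F^l$ denote the smash product with the $l$-th power of the fibre of $\Sp\to H\F_2$. Call a sequence of spectra $(C_s)_{s\ge0}$ {\em tame} if, for some $\beta$, the map $\pi_iF^{l+\beta}C_s\to\pi_iF^lC_s$ is zero whenever $l\ge s+|i|+\beta$. Tameness is preserved by suspensions, cofibres and retracts.

We use the vanishing theorem of Anderson and Davis \cite{AD,MW}. If a connective module over the Steenrod algebra is acyclic for all $P^s_t$, $s<t$, of degree less than $2^{q+1}-1$, then its Ext vanishes above a line of slope $1/(2^{q+1}-2)$ whose intercept depends only on $q$.

Consider $(\Phi^H(S^{-sU}\wedge Y_0))_{hK/H}$. The Leray--Hirsch theorem applies to $X^H$, and hence to summands of its smash powers. So the cohomology of this spectrum is filtered by shifted copies of $H^*(\Phi^HY_0)$. Its bottom degree is at least $-(2^{q+1}-2)s$. These spectra therefore form a tame sequence for each $H\ne K$.

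Let $C_s(Y)$ be the cofibre of $e^s:(S^{-sU}\wedge Y)^K\to Y^K$. Filter it by isotropy. The quotient belonging to $H=K$ vanishes, so $(C_s(Y_0))$ is tame. The same holds for each $S^{iU}\wedge Y_0$, and thus for all $Y$ in the thick subcategory which these generate.

For finite $K$-spectra, $[\Phi^KY,\Phi^KY']=\mathrm{colim}_i\,[Y,S^{iU}\wedge Y']^K$. So the retracts of the spectra $\Phi^KY$, with $Y$ in our subcategory, form a thick subcategory. It contains a rationally nontrivial spectrum, and so it contains $\Sp$ by the thick subcategory theorem \cite{HS}. We obtain $Y$ with $(C_s(Y))$ tame, and maps $S^0\xrightarrow{\iota}Y\to S^{iU}$, $i\geq0$, whose composite has degree one on fixed points.

\smallskip
{\em Step 3.} Lift $2$ to $\tilde2\in\pi_0F^1\Sp$. The class $2^\beta\tilde2^{\,s+2\beta}\iota\in\pi_0F^{s+2\beta}Y^K$ comes from $F^{s+3\beta}$, so it vanishes in $F^{s+2\beta}C_s(Y)$. It therefore lifts to a class $m_s\in\pi_0F^{s+2\beta}(S^{-sU}\wedge Y)^K$. The difference $em_{s+1}-2m_s$ comes from $\pi_1F^{s+2\beta}C_s(Y)$. After increasing $\beta$ at the outset, this difference vanishes in $\pi_0(S^{-sU}\wedge Y)^K$. Let $\mu_s$ be twice the composite of $m_{s+i}$ with $Y\to S^{iU}$.
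\end{pf}

\subsubsection{The Hurewicz map}

Let $h$ be the Hurewicz map for $MU$, and put $\xi(c)=h(o_T(c))$. It lies in the torsion free group $MU_0X_T(c)$. If $2^l$ divides $\xi(c)$, let $\xi(c;l)\in MU_0X_K(c)$ be the restriction of $\xi(c)/2^l$. The use of an Adams operation in part (c) below follows Burklund's bound on the torsion of the stable stems \cite{Bu}.

\begin{prop}\label{hurewicz}
\begin{enumerate}
\item[(a)] If $0\le\delta(c)\le c$, then $\xi(c)$ is divisible by $2^{v(m,c-\delta(c))}$. If $\delta(c)<0$, then $\xi(c)=0$.
\item[(b)] There is a constant $N$ such that $2^rz=0$ implies $e^{r+N}z=0$, for all $r$ and all $z\in MU_*X_K(c)$.
\item[(c)] For every $\varepsilon>0$ there is an integer $C_\varepsilon\ge1$ such that the function $f(c)=\lceil\varepsilon\max(\delta(c),0)\rceil+C_\varepsilon$ has two properties. Each class $2^{f(c)-1}\mu_s$ annihilates the kernel of $h$ on $\pi_0X_K(c)$. If $2^{l+f(c)}$ divides $\xi(c)$, then $\xi(c;l)$ is in the image of $h$.
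\end{enumerate}
\end{prop}

\begin{pf}
Write $x_i$ for the Euler class of $L_i$ in $MU$, and $x_S$ for the formal sum over $i\in S$. Up to a Thom class, $e=\prod_{S\ne\emptyset}x_S$.

(a) The module $MU_*X_T(c)$ is the top local cohomology of $MU^*[[x]]$, and $\xi(c)=e^c/(x_1\cdots x_k)^m$. Expand $e^c=(P+(e-P))^c$. A term with $i$ factors $e-P$ has order at least $nc+i$ in $x$, so it vanishes for $i>\delta(c)$. The other terms are multiples of $P^{c-\delta(c)}$.

\smallskip
(b) Let $\mathcal A=MU^*(BK)=MU^*[[x]]/([2](x_1),\dots,[2](x_k))$, and let $I_i=(v_0,\dots,v_{i-1})$ be the usual invariant ideals, with $v_0=2$. Put $\mathcal L_0=MU^*$. Suppose that $\mathcal L_i$ is a complete quotient of $MU^*[[x_1,\dots,x_i]]$ in which the variables are roots of $[2](t)$, with associated graded ring $(MU^*/I_i)[x_1,\dots,x_i]$. The differences of the roots $x_S$ are not zero divisors, so
\[
[2](t)=\gamma_i(t)\prod_{S\subseteq\{1,\dots,i\}}(t-x_S),
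\]
and $\gamma_i(0)$ has initial form $v_i$. Put $\mathcal L_{i+1}=\mathcal L_i[[x_{i+1}]]/(\gamma_i(x_{i+1}))$, which has the same properties.

The ring $\mathcal L=\mathcal L_k$ has local cohomology along $(x)$ only in degree $k$. In it $2=-\gamma_k(0)e$, and $\gamma_k(0)$ acts injectively on $H^k_{(x)}(\mathcal L)$. So $2^r$ and $e^r$ have the same kernel on this module. By construction, $e^k$ annihilates the kernel of $\mathcal A\to\mathcal L$. Hence $e^k$ kills $H^i_{(x)}(\mathcal A)$ for $i<k$, and it kills the kernel of $H^k_{(x)}(\mathcal A)\to H^k_{(x)}(\mathcal L)$.

The cofibre sequences $S(\infty L_i)_+\to S^0\to S^{\infty L_i}$ give a spectral sequence with $k+1$ columns from $H^*_{(x)}(\mathcal A)$ to $MU_*X_K(c)$. Its edge map is induced by the degree preserving boundary map
\begin{equation}\label{edge}
\pi_*^K\bigl(F(EK_+,MU)\wedge S^{cU-mW}\wedge S^{\infty W}\bigr)\longrightarrow MU_*X_K(c),
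\end{equation}
whose source is $\mathcal A[(x_1\cdots x_k)^{-1}]$ times a Thom class. The kernel and cokernel of $H^k_{(x)}(\mathcal A)\to MU_*X_K(c)$ are thus killed by a fixed power of $e$. This proves (b).

\smallskip
(c) Let $\psi$ be the multiplicative operation on $MU$ with $\psi(x)=[3](x)/3$. It acts by $3^i$ on $\pi_{2i}MU$. In $\mathcal A$ we have $[3](x_S)=x_S$. So $\psi(x_S)=x_S/3$, and the factor $[3](x_S)/x_S$, which occurs in the action on Thom classes, is the identity on multiples of $e$. Thus $\psi$ acts by $3^i$ on the multiples of $e$ of degree $2i$ in the source of (\ref{edge}). Since $e$ divides $\mu_0$, there is a constant $N'$ such that $\mu_0^{N'}MU_tX_K(c)$ is zero for odd $t$, while $\psi$ acts on it by $3^{t/2}$ for even $t$.

The maps $\psi\wedge\dots\wedge\psi\wedge1$ form a self map of the $MU$-Adams resolution of $X_K(c)$ over the identity. They induce the identity on $E_2^{\sigma,t}$. Consequently $E_2^{\sigma,t}$ is killed by $\mu_0^{N'}$ for odd $t$, and by $(3^{t/2}-1)\mu_0^{N'}$ for even $t$. As $\mu_0^2=2^{b_0}\mu_0$, for $t>0$ it is killed by $\mu_0^{N'+2+\nu_2(t)}$. The sum of these exponents over $1\le t\le l$ is $O(l)$.

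Let $I$ be the fibre of $\Sp\to MU$. By a theorem of Hopkins and Smith (see \cite[\S3]{Ma}), the map $I^{\wedge l}\to\tau_{\le D}\Sp$ is null for some $l=o(D)$. Take $D=2\max(\delta(c),0)+k$. Then a class of filtration at least $l$ in $\pi_0X_K(c)$ is zero, and a class in $E_2^{0,0}$ which survives to $E_{l+1}$ is in the image of $h$. So $\mu_0^{O(l)}$ kills the kernel of $h$ and carries $E_2^{0,0}$ into the image of $h$.

Finally, $\mu_0$ acts as $2^{b_0}$ on each $\mu_s$. It does so also on restrictions from $T$, because multiplication by $e$ is surjective on the top local cohomology of $MU^*[[x]]$. Any integral quotient of $\xi(c)$ by a power of two is primitive, so its restriction lies in $E_2^{0,0}$. Both assertions follow.
\end{pf}

\subsubsection{Congruences and transfers}

In the Burnside ring of $G$ put $\tau=[G/K]$ and $\theta=k!-\tau$. Multiplication by $\tau$ is $\tr\circ\res$, and $\theta$ annihilates all transfers from $K$.

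\begin{prop}\label{congruence}
\begin{enumerate}
\item[(a)] There is a constant $\kappa$ with the following property. For all $r\ge3$ and $D\ge2$ there is an integer $Q$ with $D\le Q\le(2^rD)^\kappa$ such that $o_G(c)$ is divisible by $2^r$ whenever
\[
2\delta(c)+k\le D,\qquad c>2Q,\qquad v(m,c-2Q)\ge r.
\]
\item[(b)] For every $D$ there is $M$ such that $\theta e^M=0$ in the twisted cohomology of $BG$ with coefficients in $\tau_{\le D}\Sp$.
\end{enumerate}
\end{prop}

\begin{pf}
For $r\ge3$ the Moore spectrum $\Sp/2^r$ has a homotopy commutative and associative product for which the Bockstein is a derivation \cite{AT,Ok}. Put $\mathcal R=\tau_{\le D}\Sp\wedge\Sp/2^r$.

\smallskip
{\em Thom classes.} A complex bundle $V$ has a Thom class in $\tau_{\le0}\Sp\wedge\Sp/8$. The map $\tau_{\le2i-1}\Sp\to\tau_{\le i-1}\Sp$ is a square zero extension \cite[\S7.4.1]{Lu}, so its boundary map is a derivation. Permutations of equal complex summands are homotopic to the identity. Therefore the eighth power of a Thom class lifts along this map smashed with $\Sp/8$. Likewise the $2^i$-th power of a Thom class lifts from coefficients $\Sp/2^i$ to $\Sp/2^{2i}$. It follows that $Q_0V$ has an $\mathcal R$-Thom class, for a power of two $Q_0=(2^rD)^{O(1)}$. Let $X_S\in\mathcal R^{2Q_0}(BK)$ be the resulting Euler class of $Q_0L_S$.

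A class in $\mathcal R$-cohomology which is zero in mod $2$ cohomology has vanishing $r(D+1)$-th power. Indeed, its $r$-th power is zero with coefficients $\Z/2^r$, and so has positive Postnikov filtration. Let $Q_1\ge2^rr(D+1)$ be a power of two, and put $Q=Q_0Q_1$. The binomial theorem gives
\begin{equation}\label{frob}
X_S^{Q_1}=\Bigl(\sum_{i\in S}X_i\Bigr)^{Q_1}.
\end{equation}

\smallskip
{\em Transfers.} First work in mod $2$ cohomology. An elementary abelian $2$-subgroup of $G$ with no fixed vector in $U$ is transitive on the orthants. It is then simply transitive and has rank $k$, so it is generated by reflections. A reflection outside $K$ fixes an orthant. Hence the subgroup is $K$.

The group $S_k$ acts freely on the spectrum of $H^*(BK)[e^{-1}]$, so the trace onto the invariants is surjective. Thus $e^i-\tr(z)$ restricts to zero on $K$, for some $i$ and $z$. The product of this class with $e$ restricts to zero on every elementary abelian $2$-subgroup, and is nilpotent by Quillen's theorem \cite{Qu}. So a fixed power of $e$ is a transfer. Squaring commutes with transfer modulo $2$. We may therefore write $e^{M_0}=\tr(\varphi(c_1L_1,\dots,c_1L_k))$ for a homogeneous polynomial $\varphi$.

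Now work in $\mathcal R^*(BG)$, suppressing the Thom class. The difference $e^{M_0Q_0}-\tr(\varphi(X_1,\dots,X_k))$ is zero in mod $2$ cohomology. Transfers form an ideal. After multiplying $Q_1$ by a fixed power of two, we thus have $e^Q=\tr(z')$ for some $z'$.

\smallskip
(a) Write $c-Q=Qc_1+c_2$ with $0\le c_2<Q$. By (\ref{frob}), in $\mathcal R$-homology the class $o_K(c-Q)$ is a multiple of $P(X_1,\dots,X_k)^{Q_1c_1}[(S^{2m-1})^k]$. The power $X_i^l$ kills $[(S^{2m-1})^k]$ when $Q_0l\ge m$. The coefficients of the remaining monomials are divisible by $2^r$, since $P(x^{Q_0})^{Q_1c_1}\equiv P^{Qc_1}$ modulo $2^r$ and $v(m,Qc_1)\ge r$. So $o_G(c)=\tr(z'o_K(c-Q))$ is zero in $\mathcal R$-homology. As $2\delta(c)+k\le D$, it is zero in $\pi_0(X_G(c)\wedge\Sp/2^r)$.

\smallskip
(b) The class $\theta e^Q$ is zero in $\mathcal R$-cohomology, so it is divisible by $2^r$ in $\tau_{\le D}\Sp$-cohomology. It lies in a group of positive degree, which is killed by $|G|^{D+1}$. Take $r$ large.
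\end{pf}

\section{Results and Proofs}\label{results}

\subsection{Vanishing of the Obstruction}

\begin{theo}\label{vanish}
There is a constant $C'$ with the following property. If $m$ is large and $u=w-\lceil C'\rho(m)\rceil$ is nonnegative, then $o_G(c_0-u)=0$.
\end{theo}

\begin{pf}
Put $c=c_0-u$, so that $0\le\delta(c)<n(u+1)$. By Proposition~\ref{regular}, $u=O(\log m)$, and if $C'\geq C$ then
\begin{equation}\label{reserve}
\bar v(R)\ \ge\ u+C'-C-C\log_2(R+2).
\end{equation}

{\em Choice of parameters.} We first choose a small $\varepsilon>0$ in Proposition~\ref{hurewicz}, and we choose $C'$ last. Let
\[
a=\nu_2(k!),\qquad f_s=f(c+s),\qquad r=f_0+a+b_0.
\]
There is $D_1$, depending only on $\varepsilon$, with $r(D_1+1)>2\delta(c)+k$. Let $M\ge a+N$ be given for $D_1$ by Proposition~\ref{congruence}(b), and put $c'=c-Mr$. Let $Q$ be given by Proposition~\ref{congruence}(a) for the exponent $ar$ and $D=2\delta(c')+k$. Then
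\[
\log_2Q\le\kappa an\,\varepsilon u+O_\varepsilon(\log(u+2)).
\]
Take $\varepsilon$ so small that $Q\le\sqrt m$ for large $m$, and that $(C\kappa+1)an\varepsilon\le1/4$. If $C'$ is large, then (\ref{reserve}) gives
\begin{align}
v(m,c'-2Q)&\ge ar,\label{first}\\
v\bigl(m,c+s-\delta(c+s)\bigr)&\ge s+a+b_0+2f_s\qquad(0\le s\le u).\label{second}
\end{align}
For (\ref{second}) we use that $\delta(c+s)<n(u-s+1)$.

\smallskip
{\em Passage from $G$ to $K$.} By (\ref{first}) and Proposition~\ref{congruence}(a), we can write $o_G(c')=(k!)^ry$. Since $\theta\tau=0$ and $\tau^2=k!\,\tau$, we have $(k!)^r=\theta^r+(k!)^{r-1}\tau$. Hence
\[
o_G(c)=(\theta e^M)^ry+(k!)^{r-1}\,\tr(e^{Mr}\res\,y).
\]
The first term lifts to $\pi_0(X_G(c)\wedge(\tau_{>D_1}\Sp)^{\wedge r})$, which is zero by the choice of $D_1$. Put $g=(k!/2^a)^re^{Mr}\res\,y$. It remains to prove that
\begin{equation}\label{goal}
2^{ar-a}g=0.
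\end{equation}

By (\ref{first}) and Proposition~\ref{hurewicz}(a), the class $\xi(c';ar)$ is defined. It differs from $h((k!/2^a)^r\res\,y)$ by an element killed by $2^{ar}$. As $Mr\ge ar+N$, Proposition~\ref{hurewicz}(b) shows that $h(g)=\xi(c;ar)$.

\smallskip
{\em Exchanging $2$ for $e$.} For $0\le s\le u+1$ choose $g_s\in\pi_0X_K(c+s)$ with
\[
h(g_s)=\xi(c+s;\ s+a+b_0+f_s).
\]
This is possible by (\ref{second}) and Proposition~\ref{hurewicz}(a),(c). We may take $g_0=2^{ar-r}g$. We may also take $g_{u+1}=0$, since $\delta(c_0+1)<0$. Put
\[
z_s=2^{f_s}\mu_sg_s\in\pi_0X_K(c).
\]
From $2\mu_s=e\mu_{s+1}$ we obtain
\[
z_s-z_{s+1}=2^{f_{s+1}-1}\mu_{s+1}\bigl(2^{f_s-f_{s+1}}e\,g_s-2g_{s+1}\bigr).
\]
The class in brackets has zero Hurewicz image. So $z_s=z_{s+1}$ by Proposition~\ref{hurewicz}(c), and therefore $z_0=z_{u+1}=0$. Finally $g$ is a multiple of $e$, which gives $z_0=2^{f_0+b_0+ar-r}g=2^{ar-a}g$. This is (\ref{goal}).
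\end{pf}

\subsection{The Upper Bound and the Size of the Error}

\noindent{\bf Proof of the second inequality of Theorem~\ref{main}:}
Finitely many $m$ can be absorbed in $C_k$, so let $m$ be large. Put
\[
c=c_0-w+\lceil C'\rho(m)\rceil=\chi(m)-1+\lceil C'\rho(m)\rceil.
\]
If $c\le c_0$, then $(2m,2c+1,k)$ is not admissible, by Theorem~\ref{vanish} and Corollary~\ref{obstruction}. If $c>c_0$, then $n(2c+1)>2km$, and (\ref{ramos}) gives the same conclusion. Projecting masses to a subspace shows that $J$ is nondecreasing in $d$. So $J(d,k)\le J(2m,k)\le2c$. \hfill$\square$

\medskip
\noindent{\bf Proof of Corollary~\ref{mean}:}
Suppose that $m\le N$ and $\rho(m)>\lambda+1$, where $\lambda\ge1$. Then some $am+b$ is a nonzero multiple of $2^p$, where $2^p$ is the least power of two exceeding $2^\lambda(|b|+1)^2$. This forces $0<am+b\le2aN$. So each pair $(a,b)$ accounts for at most $2aN\,2^{-\lambda}(|b|+1)^{-2}$ values of $m$. The sum over all pairs is $O(2^{-\lambda}N)$. \hfill$\square$

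\begin{exam}{\rm
Let $k=2$, and let $\alpha(l)$ be the number of ones in the binary expansion of $l$. The coefficients which define $\bar v(R)$ are binomial coefficients $\binom{i+i'}{i}$ with $i,i'=m/3+O(R+1)$. Their valuations are $\alpha(i)+\alpha(i')-\alpha(i+i')$. By the definition of $\rho$, the numbers in this range have the same binary digits beyond position $O(\rho(m)+\log(R+2))$. Hence $w=\alpha(\lfloor m/3\rfloor)+O(\rho(m))$, and Theorem~\ref{main} gives
\[
J(d,2)=\frac{2d}3-2\alpha(\lfloor d/6\rfloor)+O\bigl(\rho(\lceil d/2\rceil)\bigr).
\]
}\end{exam}

\section{The Cohomological Criterion}\label{cohom}

\subsection{Linearization of Level Structures}

Let $E$ be the Morava $E$-theory of the Honda formal group of height $k$ over $\F_2$. Let $\mathcal D$ be the quotient of $E^0(BT)=E^0[[x_1,\dots,x_k]]$ which classifies full level $2$ structures. By Drinfeld \cite[\S4]{Dr}, $\mathcal D$ is a complete regular local ring with residue field $\F_2$ and parameters $x_1,\dots,x_k$. Over it, $[2](t)$ is a unit multiple of $\prod_S(t-x_S)$, where $x_S$ again denotes the formal sum. In particular $2$ is a unit multiple of $e=\prod_{S\ne\emptyset}x_S$; compare \cite{Yo}. We show that the formal sums can be replaced by ordinary sums.

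\begin{prop}\label{linear}
There is an isomorphism $\mathcal D\cong\Z_2[[y_1,\dots,y_k]]/(P(y)-2)$ under which each $y_i$ is a unit multiple of $x_i$.
\end{prop}

\begin{pf}
Identify nonempty subsets with nonzero linear forms in $\Lambda=\F_2[x_1,\dots,x_k]$, which is the associated graded ring of $\mathcal D$. Consider the complex
\begin{equation}\label{exact}
\Lambda^k\longrightarrow\bigoplus_S\Lambda/(S)\longrightarrow\bigoplus_{\{S,S',S+S'\}}\Lambda/(S,S').
\end{equation}
The first map sends $(\vartheta_i)$ to $(\sum_{i\in S}\vartheta_i)_S$, and the second adds the three components. We claim that it is exact in the middle.

The kernel of the first map contains the vectors $(x_1^{2^l},\dots,x_k^{2^l})$ for $0\le l<k$, whose determinant is $P$. The determinant of any $k$ vectors of the kernel is divisible by every $S$. By Cramer's rule the kernel is therefore free on these vectors; this is Saito's criterion. So the image has projective dimension at most one.

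A prime of height at most two contains at most a two dimensional space of linear forms, and exactness at such a prime is immediate. At a prime of greater height, the image of the first map has depth at least two and the kernel of the second has depth at least one. Their quotient thus has no associated primes, which proves the claim.

Let $\mathfrak m$ be the maximal ideal of $\mathcal D$. Suppose we have elements $y_i$, and generators $\ell_S$ of the ideals $(x_S)$, such that
\[
f_S=\sum_{i\in S}y_i-\ell_S\in\mathfrak m^l\qquad\mbox{for all }S.
\]
For $l=2$ we can take $y_i=x_i$ and $\ell_S=x_S$. Both $2$ and $x_{S+S'}$ lie in $(x_S,x_{S'})$, and hence so does $f_S+f_{S'}-f_{S+S'}$. So the classes of the $f_S$ in $\mathfrak m^l/\mathfrak m^{l+1}$ form a cycle of (\ref{exact}). By exactness,
\[
f_S\equiv\sum_{i\in S}\vartheta_i+g_S\ell_S\pmod{\mathfrak m^{l+1}},\qquad \vartheta_i\in\mathfrak m^l,\quad g_S\in\mathfrak m^{l-1}.
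\]
Replacing $y_i$ by $y_i-\vartheta_i$ and $\ell_S$ by $(1+g_S)\ell_S$ increases $l$. In the limit, each $\sum_{i\in S}y_i$ is a unit multiple of $x_S$.

Thus $2$ is a unit multiple of $P(y)$. Since $n$ is odd, the unit has an $n$-th root, and after rescaling the $y_i$ we have $2=P(y)$. The resulting map $\Z_2[[y]]/(P-2)\to\mathcal D$ is a surjection of regular local rings of dimension $k$. It is therefore an isomorphism.
\end{pf}

\subsection{The Lower Bound}

\noindent{\bf Proof of the first inequality of Theorem~\ref{main}:}
Suppose that $(2m-1,2c,k)$ is not admissible. The test map of \cite{MVZ} is then a $K$-map $(S^{2m-1})^k\to S(cU)$. So $e^c=0$ in $E^0((\R P^{2m-1})^k)$.

Work with modules over the commutative ring spectrum $\mathbb A=E^{BT_+}$. By the Gysin sequences, the cochain spectrum of $(\R P^{2m-1})^k$ is the iterated cofibre
\[
\mathbb A/([2](x_1),\dots,[2](x_k),\,x_1^m,\dots,x_k^m).
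\]
The kernel of $\pi_0\mathbb A\to\mathcal D$ is generated by a regular sequence. The quotient $\mathbb B$ of $\mathbb A$ by this sequence has $\pi_0\mathbb B=\mathcal D$ and admits a unital product \cite{St}. Its unit extends over each $\mathbb A/[2](x_i)$ and, by means of the product, over their smash product. Now divide by the sequence $x_1^m,\dots,x_k^m$, which is regular in $\mathcal D$. We obtain a $\pi_0\mathbb A$-linear map
\[
E^0((\R P^{2m-1})^k)\longrightarrow\mathcal D/(x_1^m,\dots,x_k^m)
\]
sending $1$ to $1$. Hence $e^c$, and with it $2^c$, vanishes in the target. By Proposition~\ref{linear} the target has characteristic $2^{\chi(m)}$. So $c\ge\chi(m)$, and $J(d,k)\ge J(2m-1,k)\ge2\chi(m)-2$. \hfill$\square$

\end{document}
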